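\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Knapp examples and Lifshitz tails]
{Knapp examples for semialgebraic sets and Lifshitz tails at
  degenerate band edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  If a set $\Omega$ contains an ellipsoid of volume $v$, then a
  function with frequencies in $\Omega$ can be concentrated in volume
  $1/v$.  This is Knapp's example.

  We prove that the example is optimal, up to an arbitrarily small
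  power, for every semialgebraic set of bounded complexity in every
  dimension, and that it gives the correct $L^2\to L^q$ bound for $q$
  near $2$.  As a consequence we determine the Lifshitz exponent of
  the continuum Anderson model at a band edge of arbitrary degeneracy
  and multiplicity.  Klopp and Wolff had done this for simple edges in
  the plane.  The proof is based on polynomial partitioning in phase
  space.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A wave in a homogeneous or periodic medium, with energy confined to a
short interval, is built from frequencies lying in a thin set
$\Omega\subset\R^d$.  Many questions of harmonic analysis and spectral
theory come down to asking how small a region such a wave can occupy.
The classical uncertainty principle bounds the volume from below by
$1/|\Omega|$, which is far from the truth when $\Omega$ is curved.
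The standard competitor is \emph{Knapp's example}: if $\hat f$ is a
bump on an ellipsoid of volume $v$ inside $\Omega$, then $f$ lives on
the dual ellipsoid, whose volume is about $1/v$.  Whether anything
does better is a basic question of $L^2$ restriction theory.  It is
also close to the Fefferman--Phong form of the uncertainty principle
\cite{Fef}.

For neighborhoods of spheres and other quadrics the answer is
contained in the theorems of Stein--Tomas and Strichartz
\cite{Tom,Str}.  Ikromov and M\"uller \cite{IM} solved the $L^2$
restriction problem for real analytic surfaces in $\R^3$.  In higher
dimension and co-dimension the geometry of Knapp examples was studied
by Oberlin \cite{Obe} and Gressman \cite{Gre}.  Upper bounds are
usually derived from the decay of the Fourier transform of surface
measure, and in general this method does not match the examples.

The same question governs the \emph{Lifshitz tails} of a randomly
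perturbed crystal, that is, the exponential thinness of the density of
states at the edge of a spectral band (see the survey \cite{KM}).
Klopp \cite{Klo} proved that the Lifshitz exponent at an internal edge
equals $d/2$ exactly when the periodic density of states is
non-degenerate there.  By a recent theorem of Tao and Yang \cite{TY}
this is the case for generic potentials.  Degenerate edges were
treated by Klopp and Wolff \cite{KW} for $d=2$.  They showed that a
Lifshitz tail is always present and, when the edge belongs to a single
band, computed its exponent from Newton diagrams.  Seelmann and
T\"aufer \cite{ST}, who proved band edge localization by a method that
bypasses Lifshitz tails, point out that the extension of \cite{KW} to
higher dimensions had remained open.

In this paper we show that Knapp's example gives the smallest possible
volume for every semialgebraic $\Omega$, with no assumption on
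dimension or curvature.  We then deduce that the Lifshitz exponent
exists and is rational in every dimension, however degenerate the edge
and however many bands reach it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The main results}

A set is \emph{semialgebraic of complexity at most $k$} if it is a
Boolean combination of sign conditions on at most $k$ polynomials of
degree at most $k$.

\begin{thm}
  \label{main}
  For all $d$ and $k$ there is $\gamma>0$ with the following property.
  Let $\Omega\subset[-1,1]^d$ be semialgebraic of complexity at most
  $k$, let $0<v<1$, and suppose that no ellipsoid in $\Omega$ has
  volume greater than $v$.  Let $f\in L^2(\R^d)$, with $\hat f=0$
  outside $\Omega$.
  \begin{enumerate}
  \item[(a)] If $0<\theta<1$ and $E$ is any measurable set with
    $|E|\le v^{\theta-1}$, then
    \[ \|f\|_{L^2(E)}\le C(d,k,\theta)\,v^{\gamma\theta}\|f\|_2. \]
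  \item[(b)] If $2\le q\le2+4\gamma$ and $\kappa>0$, then
    \[ \|f\|_q\le C(d,k,\kappa)\,v^{\frac12-\frac1q-\kappa}\|f\|_2. \]
  \end{enumerate}
\end{thm}

By Knapp's example, neither the threshold $v^{-1}$ in (a) nor the
exponent $\frac12-\frac1q$ in (b) can be improved.

We now describe the random model.  On $L^2(\R^d)$ let
\[
  H_\omega=H_0+V_\omega,\qquad H_0=-\Delta+V_0,\qquad
  V_\omega=\sum_{n\in\Z^d}\omega_nV_1(\cdot-n).
\]
Here $V_0$ is real, bounded and $\Z^d$-periodic.  The single-site
potential $V_1\ge0$ is bounded, has compact support, and exceeds a
positive constant on some ball.  The $\omega_n\in[0,1]$ are
independent and identically distributed, with mean $\mu>0$ and
\begin{equation}
  \label{law}
  \log\big|\log\mathbb P(\omega_0\le t)\big|=o(|\log t|)
  \qquad (t\to0).
\end{equation}
We assume that $0$ is an \emph{open band edge}: $0\in\sigma(H_0)$, and
some interval $(-a_*,0)$ is free of the spectrum of $H_0+t\bar V$ for
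all $t\in[0,1]$, where $\bar V=\sum_nV_1(\cdot-n)$.  Let $N$ be the
integrated density of states of $H_\omega$.  Let $\lambda(\xi)$ be the
lowest non-negative Floquet eigenvalue of $H_0$, and let $v(\eps)$ be
the largest volume of an ellipsoid in
\[ \Omega_\eps=\{\xi\in[-\pi,\pi]^d:\lambda(\xi)\le\eps\}. \]

\begin{thm}
  \label{lifshitz}
  There is a rational number $\alpha\in(0,d/2]$ such that
  $v(\eps)\asymp\eps^\alpha$ as $\eps\to0$, and
  \[
    \lim_{\eps\to0^+}
    \frac{\log\big|\log\big(N(\eps)-N(0)\big)\big|}{\log\eps}=-\alpha .
  \]
\end{thm}

For instance, if $\lambda$ is comparable to the squared distance from
a round sphere of dimension $j$, then $\alpha=d/2-j/4$, whereas
$|\Omega_\eps|\asymp\eps^{d/2-j/2}$.

Both theorems are proved in Section~\ref{sec:proof}, using the tools
collected in Section~\ref{sec:prelim}.  The difficulty in
Theorem~\ref{main} is that $f$ and $E$ have no structure.  We
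decompose $f$ into pieces with semialgebraic support and phase by
cutting phase space along polynomial hypersurfaces.  The fiber over a
point $x$ is isotropic, so it meets only about the square root of the
number of pieces.  This is exactly the amount of overlap that
orthogonality can pay for.  For a single piece, the Fourier transform
can be computed one variable at a time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and notation}
\label{sec:prelim}

\subsection{Tame sets}

In the proof of Theorem~\ref{main} the numbers $d,k,\theta$ are fixed
and $v$ is small.  A set or map is \emph{tame} if it is semialgebraic,
with complexity bounded independently of $v$, $\Omega$, $E$ and $f$.
Tame maps need not be continuous.  The constants implied by $\lesssim$,
$O(\cdot)$ and the word ``bounded'' may depend on all fixed parameters,
on orders of derivatives, and on these complexities.  In contrast,
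\emph{the letters $C$ and $c$ in exponents denote positive numbers
  that depend only on $d$ and $k$}; they may change from line to line.
A quantity is \emph{negligible} if it is $O(v^l)$ for every $l$.  We
write $B_r$ for the ball of radius $r$ about the origin.

We freely use cell decomposition, definable choice and uniform
triangulation \cite{vdD}.  We also use the Yomdin--Gromov lemma
\cite{Bur}: for each $l$, a bounded tame set of dimension $j$ is
covered by $O(1)$ images of tame maps defined on $(0,1)^j$ with $C^l$
norm $O(1)$.  Finally, we need the Remez inequality \cite{BG}.  If
$p\ne0$ is a polynomial of degree at most $l$ and $F$ is a convex
body, then $|p|\le t\sup_F|p|$ on a proportion $O(t^{1/l})$ of $F$.
In particular, dilating $F$ by $t\ge1$ increases the supremum by a
factor $O(t^l)$.

\begin{lemma}
  \label{tame}
  \begin{enumerate}
  \item[(i)] If $X\subset\R^j$ and $g:X\to\R^j$ are tame, then
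    $\int_X|\det Dg|\lesssim|g(X)|$.
  \item[(ii)] A bounded tame set of dimension $j\ge1$ and
    $j$-dimensional measure $O(t^j)$ lies within $O(t)$ of a tame
    subset of its closure of smaller dimension.
  \item[(iii)] Let $t\ge2$.  Outside a set of measure $O(1/t)$, a
    positive tame function on a subset of $[0,1]^d$ takes its values in
    $O(\log t)$ dyadic intervals.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (i) is the area formula, since finite fibers have $O(1)$ points.
  For (ii), split the set into parts of smaller dimension and $O(1)$
  graphs of bounded slope over open subsets of coordinate $j$-planes.
  Every point of such an open set is within $O(t)$ of its boundary.

  In (iii), the function $g$ satisfies a non-trivial equation
  $\sum p_i g^i=0$ with polynomial coefficients of bounded degree.  By
  Remez, outside a set of measure $O(1/t)$ each non-zero $|p_i|$ is
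  within a factor $t^{O(1)}$ of its supremum.  The two largest terms
  of the sum are comparable, so $g$ is within a factor $t^{O(1)}$ of
  one of $O(1)$ constants.
\end{proof}

\subsection{Isotropic sets and polynomial partitions}

Let $\varpi$ be a $2$-form whose coefficients have bounded Lipschitz
norm.  A bounded tame set $X$ is \emph{$\beta$-isotropic} if
$\int|g^*\varpi|\lesssim\beta$ for every tame map $g:[0,1]^2\to X$.

\begin{lemma}
  \label{iso}
  Let $X$ be $\beta$-isotropic.
  \begin{enumerate}
  \item[(i)] Its $O(t)$-neighborhood is $(\beta+t)$-isotropic.
  \item[(ii)] If $X\subset\R^{2r}$ and all singular values of $\varpi$
    are $\gtrsim a\ge\beta$, then $X$ lies within
    $O((\beta/a)^{1/2r})$ of a tame set of dimension at most $r$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) Given $g$ with values in the neighborhood, choose a tame
  $\tilde g$ with values in $X$ and $g-\tilde g=O(t)$.  The form
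  $g^*\varpi-\tilde g^*\varpi$ is a sum of terms $h_0\,dh_1\wedge dh_2$,
  where $h_1,h_2$ are tame, all three functions are bounded, and one of
  them is $O(t)$.  Apply Lemma~\ref{tame}(i).

  (ii) Suppose $j=\dim X>r$.  The restriction of $\varpi$ to a subspace
  of dimension $j$ has norm $\gtrsim a$.  Hence the volume element of
  $X$ is $\lesssim a^{-1}\sum_{|I|=j-2}|\varpi\wedge dx_I|$.  Slicing by
  $x_I=\mathrm{const}$ shows that $X$ has measure $O(\beta/a)$.  Apply
  Lemma~\ref{tame}(ii) and repeat; the closure of $X$ is
  $\beta$-isotropic by (i).
\end{proof}

The next lemma combines the partitioning theorem of Guth and Katz
\cite{GK} with the walls of \cite{Gut} and the bounded degree
iteration of \cite{SoT}.

\begin{lemma}
  \label{partition}
  Let $r\ge1$ and $t,\kappa>0$, and fix a bound for the complexity of
  the sets $F$ below.  Any $n$ points of $\R^{2r}$, with non-negative
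  weights of sum $W$, can be divided into groups so that
  \begin{enumerate}
  \item[(i)] each group lies within $t$ of the zero set of a non-zero
    polynomial of degree $O(1)$;
  \item[(ii)] for every tame $F$ of dimension at most $r$, the square
    roots of the weights of the groups that come within $t$ of $F$ add
    up to $O(n^\kappa W^{1/2})$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We may assume $W>0$, and we add $W/n$ to each weight.  For each $D$
  there is a non-zero polynomial of degree at most $D$ such that every
  component of the complement of its zero set carries at most a
  fraction $C_1D^{-2r}$ of the weight \cite{GK}.  The set $F$ meets at
  most $C_1D^r$ components \cite[Theorem A.2]{SoT}.  Here $C_1$ does
  not depend on $D$.  Let the points within $t$ of the zero set form a
  group, sort the other points by components, and repeat in each
  component.

  If one of these other points is within $t$ of $F$, then $F$ meets
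  its component.  So the groups of generation $i$ contribute at most
  $(C_1D^r)^i(C_1D^{-2r})^{i/2}(2W)^{1/2}=C_1^{3i/2}(2W)^{1/2}$.  For
  $D\ge C_1$ no points remain once $D^i>2n$.  It suffices to take $D$
  large.
\end{proof}

\subsection{Ellipsoids and invariants}

We detect large ellipsoids by polynomial inequalities.  The method of
minimal vectors was brought to this subject by Gressman \cite{Gre}.

\begin{lemma}
  \label{invariants}
  On the space of real polynomials in $d$ variables of degree at most
  $l$ there are finitely many polynomial functions $\mathbf I_j$,
  homogeneous of degrees $n_j\ge1$, and numbers $w_j>0$, such that
  \begin{enumerate}
  \item[(i)] $\mathbf I_j(F\circ g)=(\det g)^{w_j}\mathbf I_j(F)$ for
    every linear map $g$ with $\det g>0$;
  \item[(ii)] if $F(0)=1$ and $|\mathbf I_j(F)|\le t^{-w_j}$ for all
    $j$, then $F>0$ on an ellipsoid of volume $\gtrsim t$ centered at
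    $0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take non-constant generators of the ring of $SL_d(\R)$-invariants of
  $F-F(0)$ that are homogeneous in each homogeneous part of $F$.  This
  gives (i), and by scaling we may take $t=1$ in (ii).  Let $Z$ have
  the least norm in the closure of the orbit of $F-1$.  The vectors
  whose norm cannot be decreased by the group form a closed cone
  containing $Z$.  On this cone the $\mathbf I_j$ have no common zero
  except $0$, because a common zero has $0$ in the closure of its real
  orbit \cite{Bir}.  By compactness,
  $\|Z\|\lesssim\max_j|\mathbf I_j(Z)|^{1/n_j}\le1$.  Thus $F\circ g$
  has bounded coefficients for some $g\in SL_d(\R)$, and it is positive
  on a ball of radius $\gtrsim1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main results}
\label{sec:proof}

\subsection{Reduction to an analytic multiplier}

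Let $P$ be the product of the non-zero polynomials defining $\Omega$,
normalized so that its largest coefficient has modulus $1$, and put
$I_j(\xi)=\mathbf I_j(P(\xi+\cdot))$.  An ellipsoid that meets $\Omega$
and on which $P\ne0$ is contained in $\Omega$.  By
Lemma~\ref{invariants}, each $\xi\in\Omega$ therefore satisfies
$|I_j(\xi)|\gtrsim v^{-w_j}|P(\xi)|^{n_j}$ for some $j$.

By Remez, the part $\Omega'$ of $\Omega$ where $|P|<v^C$ has measure
$O(v^2)$ for a suitable $C$.  Hence
$\|\one_E\one_{\Omega'}(D)\|\le(|E||\Omega'|)^{1/2}\lesssim v^{1/2}$.
The rest of $\Omega$ is a union of $O(\log^2v)$ sets.  On each of them
$|P|\asymp P_0$ and $|I|\asymp I_0$, where $(I,n,w)=(I_j,n_j,w_j)$ for
one $j$, and
\[ v^C\lesssim P_0,I_0\lesssim1,\qquad I_0\gtrsim v^{-w}P_0^n. \]
Fix one of these sets and a real $\chi_0\in C_c^\infty$ equal to $1$ on
$[-1,1]^d$.  Put
\[
  R=m(D),\qquad
  m=\chi_0\,e^{-P^2/P_0^2}\big(e^{-I^2/I_0^2}-e^{-2I^2/I_0^2}\big).
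\]
Since $m\gtrsim1$ on the chosen set, Theorem~\ref{main}(a) will follow
from
\begin{equation}
  \label{goal}
  \|\one_ER\|\lesssim v^{c\theta}.
\end{equation}

\subsection{Fourier transforms of tame states}

We first test $R$ on functions with tame support and phase.  It is
essential that the exponent does not depend on their complexity.

\begin{prop}
  \label{test}
  Let $x:\R^d\to\R^d$ be a tame polynomial bijection with
  $|\det Dx|\equiv J>0$, and let $S$ be a real tame function.  Then
  $u=J^{-1/2}\one_{x(B_4)}e^{iS}$ satisfies $\|Ru\|_2\lesssim(Jv)^c$.
\end{prop}

A \emph{state} is a function $u=\one_Yae^{iS}$ with $Y$, $a>0$ and $S$
tame, together with a tame map $s:Y\to[0,1]^d$, its \emph{frame}.  The
\emph{mass} of a set is the integral of $a^2$ over it.  For $t\ge1$ put
\[
  \cC(t)=\{(z,\nabla S(z)+Ds(z)^T\tau):z\in Y,\ \tau\in[-t,t]^d\}.
\]
This subset of phase space has convex fibers over $Y$, and its volume
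is $O(t^d)$ by Lemma~\ref{tame}(i).  On phase space consider the
polynomials $A(z,\zeta)=J^{-w}I(\zeta)$ and $B(z,\zeta)=P(\zeta)^n$.
When we apply the unitary Fourier transform $\mathcal F_j$ in one
variable, we carry $A$ and $B$ along by the rotation
$(z_j,\zeta_j)\mapsto(\zeta_j,-z_j)$.  For large $K$, call the state
\emph{$K$-good} if $a^2\lesssim K|\det Ds|$ and
\begin{equation}
  \label{good}
  \big|\cC(t)\cap\{|A|>t^C|B|\}\big|\lesssim1/t
  \qquad\text{for all }t\ge K.
\end{equation}
The exponent in \eqref{good} will be increased a number of times that
depends only on $d$.

\begin{lemma}
  \label{criteria}
  Let $u$ and $\tilde u$ be states, with
  $\tilde a^2\lesssim K|\det D\tilde s|$.
  \begin{enumerate}
  \item[(i)] If $\sup|A|\lesssim K\sup|B|$ on almost every fiber of
    $\tilde\cC(1)$, then $\tilde u$ is $K$-good.
  \item[(ii)] If $u$ is $K$-good and at least half of each fiber of
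    $\tilde\cC(1)$ lies in $\cC(K)$, then $\tilde u$ is $K^C$-good after
    removing a tame set of mass $O(1/K)$.
  \item[(iii)] If $u$ is $K$-good, $\tilde Y\subset Y$,
    $\tilde S-S=O(1)$ and $|\det D\tilde s|\lesssim K|\det Ds|$, then
    $\tilde u$ is $K$-good.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) By Remez, on a fiber of $\tilde\cC(t)$ we have
  $\sup|A|\le t^C\sup|B|$, and $|B|\ge t^{-C}\sup|B|$ outside a
  proportion $O(t^{-d-1})$.

  (ii) Use \eqref{good} with $t=K^2$.  Outside a set of base points of
  mass $O(1/K)$, we have $|A|\le K^C|B|$ on a quarter of the fiber, and
  so $\sup|A|\lesssim K^C\sup|B|$ by Remez.  Remove the tame set where
  the last inequality fails, and apply (i).

  (iii) If $g$ is bounded and tame and $\nabla g=Ds^T\tau$, then
  Cramer's rule and Lemma~\ref{tame}(i) give
  \begin{equation}
    \label{cramer}
    \int|\tau|\,|\det Ds|\,dz\lesssim1.
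  \end{equation}
  Apply this to $\tilde S-S$ and to the components of $\tilde s$.  It
  shows that $\tilde\cC(t)\subset\cC(t^{d+4})$, except over a set on
  which $\int|\det Ds|\lesssim t^{-d-2}$.  The part of $\tilde\cC(t)$
  over that set has volume $O(Kt^{-2})$.
\end{proof}

\begin{lemma}
  \label{partial}
  If $u$ is $K$-good, then $\mathcal F_ju$ is within $O(1/K)$ in $L^2$
  of a sum of $O(K^C)$ states that are $K^C$-good.
\end{lemma}

\begin{proof}
  A $K$-good state is $K'$-good for $K'\ge K$.  Approximations of this
  kind can therefore be composed, by using a higher power of $K$ at
  each stage.  Take $j=1$ and write $z=(z_1,z')$.

  \emph{Step 1: a normal form.}  We may assume that $S$ is smooth on
  the open set $Y$.  The frame is injective on $O(1)$ pieces of $Y$.
  So, by Lemma~\ref{tame}(iii), a positive tame function takes its
  values in $O(\log t)$ dyadic intervals outside a set of mass
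  $O(K/t)$.  Apply this to $a$, and approximate $a$ by a step function.
  Then split according to the sign and dyadic size of $\partial_1^2S$.
  Next decompose into cells $c_1(z')<z_1<c_1(z')+w_1(z')$ and split
  according to the dyadic size of $w_1$.  Do the same in the base with
  $z_2$, and so on.  Discard the pieces of mass less than $K^{-C}$.

  Each remaining piece has constant amplitude.  The triangular map
  $\theta_i=(z_i-c_i)/w_i$ takes its support onto $(0,1)^d$, with
  Jacobian comparable to the inverse volume of the support.  By
  Lemma~\ref{criteria}(iii), the piece is $K^C$-good with the frame
  $(\theta,s'(z'))=(\theta_1,\dots,\theta_d)$.  We rename $K^C$ as $K$.

  Substitute $z_1=c_1+w_1\theta$ and $\sigma=w_1\zeta_1$.  Up to the
  factor $e^{-ic_1\zeta_1}$, this turns $\mathcal F_1$ into the Fourier
  transform from $\theta$ to $\sigma$.  Moreover, if
  $\zeta_1dz_1+\zeta'dz'=\sigma\,d\theta+\tilde\zeta'dz'$, then
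  \[
    -z_1\,d\zeta_1+\zeta'dz'+d(c_1\zeta_1)
    =-\theta\,d\sigma+\tilde\zeta'dz'.
  \]
  So inclusions between the sets $\cC$ can be checked in the new
  variables.  There
  \[
    u=b(z')e^{i\Sigma(\theta,z')}\one_{0<\theta<1},\qquad
    b^2\lesssim K|\det Ds'|,
  \]
  and $\Sigma_{\theta\theta}$ has constant sign and modulus comparable
  to a constant $\nu\ge0$.  Let $t$ be a large power of $K$.

  \emph{Step 2: $\nu\le t^{20}$.}  Cut $(0,1)$ into about $t^{11}$ equal
  intervals.  On each, replace $\Sigma$ by a function affine in
  $\theta$, with error $O(t^{-2})$, and rescale the interval to $(0,1)$.
  By Lemma~\ref{criteria}(iii) we obtain $t^C$-good states with
  $\Sigma=\alpha(z')+\beta(z')\theta$.  The transform of such a state
  is $be^{i\alpha}h(\sigma-\beta)$, where $h$ is the transform of
  $\one_{(0,1)}$.  Approximate $h$ by a step function on $[-T,T]$ with
  $t^C$ steps, where $T=t^C$.  Give the resulting states the frame
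  $((\sigma-\beta+T)/2T,\,s')$.  The point of a new fiber with parameter
  $(\tau_1,\tau')$ has
  \[
    \theta=-\tau_1/2T,\qquad \sigma-\Sigma_\theta=O(T),\qquad
    \tilde\zeta'=\nabla'\Sigma(\theta,z')+Ds'^T\tau'.
  \]
  It lies in $\cC(T)$ when $\tau_1<0$, so Lemma~\ref{criteria}(ii)
  applies.

  \emph{Step 3: $\nu>t^{20}$.}  Call $(\theta,z')$ regular if
  $[\theta-1/t,\theta+1/t]\subset(0,1)$ and, on this interval, the
  first derivatives of $\Sigma_{\theta\theta}$ in the coordinates
  $(\theta,s')$ are at most $t\nu$ in modulus.  Apply \eqref{cramer} to
  $\Sigma_{\theta\theta}/\nu$.  Since a tame subset of a line has $O(1)$
  components, the irregular points have mass $O(K/t)$.  For regular
  points define
  \[
    \tilde u(\sigma,z')=b\,|\Sigma_{\theta\theta}|^{-1/2}
    e^{i(\Sigma-\sigma\theta)\pm i\pi/4},\qquad
    \sigma=\Sigma_\theta(\theta,z'),
  \]
  where the sign is that of $\Sigma_{\theta\theta}$, with the frame
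  $(\theta(\sigma,z'),s')$.  At these points
  $\mathcal F_1u=(1+O(1/t))\tilde u$.  This follows from Taylor's
  formula within $t\nu^{-1/2}$ of the stationary point and van der
  Corput's first derivative test elsewhere.  As
  $\|\tilde u\|_2^2=\|u\|_2^2-O(K/t)$, we get
  $\|\mathcal F_1u-\tilde u\|_2^2\lesssim K/t$.

  The point of a new fiber with parameter $(\tau_1,\tau')$ lies over
  $(\theta+\Delta,z')$, where
  $\Delta=-\tau_1/\Sigma_{\theta\theta}=O(1/\nu)$, and has
  \[
    \tilde\zeta'=\nabla'\Sigma(\theta,z')
    +\Delta\nabla'\Sigma_\theta(\theta,z')+Ds'^T\tau'.
  \]
  By Taylor's formula, $(\sigma,\tilde\zeta')$ differs from
  $\nabla\Sigma(\theta+\Delta,z')$ by $O(1+t\nu\Delta^2)=O(1)$ in the
  old frame.  Again Lemma~\ref{criteria}(ii) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
  We may assume that $Jv$ is small.  Give $u$ the frame $x^{-1}$,
  rescaled to the unit cube.  The fibers of $\cC(1)$ are
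  parallelepipeds of volume $\asymp1/J$.  By Lemma~\ref{invariants}(i),
  $J^{-w}\sup|I|\lesssim\sup|P|^n$ on each of them.  So $u$ is $K$-good
  for all large $K$.  Apply Lemma~\ref{partial} in each variable in
  turn.  For the final states $A$ and $B$ depend only on the base
  point, and \eqref{good}, with $t$ a large power of $K$, gives
  \[ \int_{\{|I|>K^CJ^w|P|^n\}}|\hat u|^2\,d\xi\lesssim1/K. \]
  Choose $K$ so that $K^{C+n+1}(Jv)^w=1$.  Outside the domain of
  integration, either $|P|\ge KP_0$ or $|I|\lesssim I_0/K$.  In both
  cases $m=O(1/K)$.
\end{proof}

\subsection{Charts and phase space cutoffs}

Fix $N_0=N_0(d,k)$ with $\partial^\alpha m=O(v^{-(N_0-2)|\alpha|})$.
Let $\kappa>0$ be small, and put
\[ \Lambda_0=v^{-N_0},\qquad\eta=\Lambda_0^{-\kappa}. \]
A \emph{chart} consists of a tame polynomial bijection $x$ of $\R^d$
with $|\det Dx|\equiv J\le\Lambda_0^d$, a real tame polynomial $S$, and
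a \emph{frequency} $\Lambda\in[\eta^{-19},\Lambda_0]$.  It defines a
unitary operator by $(Ug)(x(s))=J^{-1/2}e^{iS(s)}g(s)$.

Take a real $\varphi\in C_c^\infty((-1,1)^d)$ with
$\sum_{n\in\Z^d}\varphi(\cdot-n)^2=1$.  For a \emph{lattice point}
$p=(s_p,\sigma_p)\in\eta\Z^{2d}$ and a set $X$ of such points, put
\[
  T_p=\varphi\Big(\frac{D/\Lambda-\sigma_p}{\eta}\Big)
  \varphi\Big(\frac{s-s_p}\eta\Big),\qquad
  \chi_X=\sum_{p\in X}T_p^*T_p.
\]
Since $\sum_pT_p^*T_p=1$, we have, for pairwise disjoint $X_i$,
\begin{equation}
  \label{bessel}
  \|\chi_Xf\|^2\le\sum_{p\in X}\|T_pf\|^2,\qquad
  \Big\|\sum\chi_{X_i}b_i\Big\|^2\le\sum\|b_i\|^2.
\end{equation}
Let $\cP$ be the set of lattice points in $B_3\times B_3$, let
$\Pi=\chi_\cP$, and let $\varpi=d\sigma\wedge ds$.

The proof of the next lemma uses a contour deformation of the kind
familiar from analytic microlocal analysis \cite{Sjo}.  It needs no
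upper bound on the size of the phase.

\begin{lemma}
  \label{front}
  For two charts of the same frequency there is a tame set
  $\cG\subset\R^{2d}\times\R^{2d}$, $\eta$-isotropic for
  $d\sigma\wedge ds-d\sigma'\wedge ds'$, such that $T_pU^*RU'T_{p'}^*$
  is negligible for $(p,p')\in\cP^2\setminus\cG$.
\end{lemma}

\begin{proof}
  Treat the two terms $\chi_0e^{-W}$ of $m$ separately, and put
  \[
    \Phi(z)=S'(s')-S(s)+\xi\cdot(x(s)-x'(s'))+iW(\xi),\qquad
    z=(s,s',\xi).
  \]
  This is a tame polynomial with $\im\Phi\ge0$ on $\R^{3d}$.  Let
  $\mathcal L$ consist of the real parts of those points
  $(z,\zeta)=(z,\nabla\Phi(z)/\Lambda)$, $z\in\mathbb C^{3d}$, that are
  bounded and have imaginary part $O(\eta)$.  On the graph of a
  gradient $d\zeta\wedge dz=0$, so
  $d\re\zeta\wedge d\re z=d\im\zeta\wedge d\im z$ there.  By
  Lemma~\ref{tame}(i), $\mathcal L$ is $\eta$-isotropic.  Let $\cG$ be
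  the set of $(s,\sigma,s',\sigma')$ such that
  $(s,s',\xi;\sigma,-\sigma',0)$ is within $O(\eta)$ of $\mathcal L$ for
  some $\xi$.  It is $\eta$-isotropic by Lemma~\ref{iso}(i).

  Up to factors $v^{-C}$, the frequency kernel of $T_pU^*RU'T_{p'}^*$
  is $\int e^{i(\Phi-\Lambda\zeta\cdot z)}a(z)\,dz$, where $\zeta$ is
  within $O(\eta)$ of $(\sigma_p,-\sigma_{p'},0)$ and
  $\partial^\alpha a=O(\eta^{-|\alpha|})$.  Write $1$ as an integral of
  the Gaussians $e^{-\Lambda(z-z_0)^2}$ over $z_0$, and write $a$ as a
  Fourier integral.  With negligible error, we keep only the $z_0$
  within $\eta$ of the support of $a$ and the frequencies below
  $\eta\Lambda$; the latter are absorbed into $\zeta$.  It remains to
  estimate $\int_\Gamma e^{i\Psi}dz$, where
  \[
    \Psi=\Phi-\Lambda\zeta\cdot z+i\Lambda(z-z_0)^2,\qquad
    \Gamma=\{z\in\R^{3d}:|z-z_0|\le\eta\}.
  \]
  If $(p,p')\notin\cG$, then $|\nabla\Psi|\ge\eta\Lambda$ on the complex
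  ball $|z-z_0|\le2\eta$.  Let $Y$ be the part of this ball where
  $\im\Psi\ge\eta^2\Lambda$.  Then $\partial\Gamma\subset Y$, and
  $\im\Psi\ge0$ on $\Gamma$.  Following the gradient of $\im\Psi$ at
  unit speed for time $\eta$ moves $\Gamma$ into $Y$ and keeps
  $\partial\Gamma$ in $Y$.  So $\partial\Gamma$ bounds in $Y$.  The
  pair $(Y,\partial\Gamma)$ is tame, so by uniform triangulation
  $\partial\Gamma$ bounds a tame chain $\Gamma'$ in $Y$ with bounded
  multiplicities.  Such a chain has volume $O(1)$.  By Stokes' theorem,
  $\int_\Gamma e^{i\Psi}dz=\int_{\Gamma'}e^{i\Psi}dz
  =O(e^{-\eta^2\Lambda})$, which is negligible.
\end{proof}

New charts will come from the following sets.  Split the coordinates
of $\R^d$ as $u=(u_1,u_2)$, where either group may be empty, and let
\[
  \Theta(u)=s_0+\mathcal O\big(\varrho u_1,\ G(u_1)+\delta u_2\big),
  \qquad\delta^\kappa\le\varrho\le1,\qquad
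  \operatorname{diam}\Theta(B_5)\le1.
\]
Here $\mathcal O$ is orthogonal, and $G$ is a polynomial map of bounded
degree with bounded coefficients.  Let $\tilde S(u_1)$ be a real
polynomial of the same kind.  We call
\[
  \big\{(\Theta(u),\sigma):|u|\le1,\
  |D\Theta(u)^T\sigma-\nabla\tilde S(u)|\le4\delta\big\}
\]
a \emph{$\delta$-cell}.  Define
$(Vg)(\Theta(u))=|\det D\Theta|^{-1/2}e^{i\Lambda\tilde S(u)}g(u)$.  If
$\Lambda\ge\eta^{-20}$ and $\eta^{1/6}\le\delta\le1/4$, then $UV$ is the
operator of a new chart, to which we assign the frequency
$\Lambda_1=4\delta\Lambda$.  Let $\Pi_1$ be its cutoff.  If
$X\subset\cP$ lies in the cell, then
\begin{equation}
  \label{newchart}
  (1-\Pi_1)V^*\chi_X\quad\text{is negligible.}
\end{equation}
Indeed, for $p\in X$ the range of $V^*T_p^*$ consists of superpositions
of the functions
$\varphi((\Theta(u)-s_p)/\eta)\,e^{i\Lambda(\sigma\cdot\Theta-\tilde S)}$
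with $\sigma-\sigma_p=O(\eta)$.  Their supports have diameter
$O(\eta/\delta\varrho)=o(\delta)$ and lie in $B_2$.  There the phase has
gradient at most $2\Lambda_1$ and higher derivatives $O(\Lambda)$.
Against a frequency larger than $\frac52\Lambda_1$, each integration by
parts gains $\Lambda\Lambda_1^{-2}+(\eta\Lambda_1)^{-1}\le\eta$.

\subsection{Splitting an isotropic relation}

Fix $\cG$ as in Lemma~\ref{front} and weights $\mathsf w(p)\ge0$ on
$\cP$.  A \emph{block} is a product $X\times X'\subset\cP^2$.  A
\emph{layer} is a family of blocks $X_i\times X_i'$ such that the $X_i$
are pairwise disjoint and the $X_i'$ are pairwise disjoint.  A
\emph{splitting} of $X\times X'$ is a family of pairwise disjoint
sub-blocks, arranged in layers, that covers $\cG\cap(X\times X')$.  One
of its layers has \emph{crossing number} at most $K$ if, for every
$s\in\R^d$,
\[ \sum_i\mathsf w(X_i')^{1/2}\le K\,\mathsf w(X')^{1/2}, \]
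where the sum is over those $i$ for which some $p\in X_i$ has
$|s_p-s|\le2d\eta$.

Cutting $X$ and $X'$ into $K$ parts each gives $K^2$ layers of one
block, with crossing number at most $1$.  If each block of a layer is
split in turn, we can merge the $j$-th layers of these splittings, for
each $j$.  The numbers of layers multiply, and so do the crossing
numbers.

\begin{lemma}
  \label{split}
  There is $c_0=c_0(d,k,\kappa)>0$, independent of the complexity of
  $\cG$, such that $\cP\times\cP$ has a splitting of the following
  kind.  Each layer has a dyadic scale
  $\delta\in[\eta^{1/6},\eta^{c_0}]$.  There are $O(\delta^{-\kappa})$
  layers of scale $\delta$, their crossing numbers are
  $O(\delta^{-\kappa})$, and each of their sets $X_i$, $X_i'$ lies in a
  $\delta$-cell.
\end{lemma}

\begin{proof}
  We prove the following by induction on $n$, for all $\kappa$.  Let
  $t\ge\eta$ be small, and let $X$ and $X'$ lie within $O(t)$ of bounded
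  tame sets whose dimensions add up to at most $n$.  Then $X\times X'$
  has such a splitting, with $\delta\in[t^{1/6},t^{c(n,\kappa)}]$.  The
  lemma is the case $n=4d$, $t=\eta$.  For $n<0$ the block is empty.

  Put $\iota=\frac12\kappa\,c(n-1,\kappa/2)$.  Consider $O(t_1^{-\iota})$
  layers, with crossing numbers $O(t_1^{-\iota})$, whose blocks lie
  within $O(t_1)$ of tame sets of smaller total dimension.  Here
  $t_1\ge t$ is a fixed positive power of $t$.  We call such layers
  \emph{harmless at scale $t_1$}.  The induction hypothesis with
  $\kappa/2$ disposes of them, because the resulting scales satisfy
  $t_1^{-\iota}\le\delta^{-\kappa/2}$.  Below, $Q$ is a number that is
  large in terms of $d$, $k$, $\kappa$ and $\iota$.

  \emph{Step 1: constant ranks.}  By the Yomdin--Gromov lemma we may
  assume that $X$ and $X'$ lie within $O(t)$ of the images of tame maps
  $g$ and $g'$ on unit cubes, with bounded derivatives up to an order
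  that is large in terms of $Q$.  Choose a parameter in the cube for
  each point.  Let $\pi(s,\sigma)=s$, and consider the at most $8d$
  singular values of $g^*\varpi$, $g'^*\varpi$, $D(\pi g)$ and
  $D(\pi g')$.  Put $a_i=t^{Q^{i-8d-1}}$ for $0\le i\le8d+1$.

  The set where a given singular value is at least $a_i$ is tame.  The
  points whose parameters are within $O(a_0)$ of the boundary of such a
  set, or of the cube, give $O(1)$ blocks that are harmless at scale
  $a_0$.  Sort the other points by parameter cubes of side $a_0$.  For
  each pair of cubes there is an $i$ such that, on the doubled cubes,
  no singular value lies in $[b,a)$, where $a=a_i$ and $b=a_{i+1}=a^Q$.
  Cut further into parameter balls of radius $a^C$, small enough for
  the constructions below.  For each $i$ this gives $O(a^{-C})$ blocks.

  Fix one block.  Let $2r$ and $2r'$ be the numbers of singular values
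  of $g^*\varpi$ and $g'^*\varpi$ that are at least $a$.  Write
  $F\prec h$ for $F=O(a^{-C}h)$.  All functions constructed below have
  derivatives of order $l$ of size $O(a^{-C(l+1)})$.  Hence $F\prec h$
  implies $dF\prec h^{1/2}$ by interpolation.  Also, on our balls they
  agree with Taylor polynomials of degree $O(Q)$ up to $O(b)$ in $C^1$.

  \emph{Step 2: the case $r=r'=0$.}  Take orthonormal coordinates
  $s=(s_1,s_2)$ in which $s_1$ corresponds to the large singular values
  of $D(\pi g)$ at the center.  Use $y=s_1\circ g$ as part of a
  coordinate system $(y,z)$ on the parameter ball.  The gap in the
  singular values gives $\partial_zs_2\prec b$.  Hence
  $s_2-G(y)\prec b$ for $G(y)=s_2(y,0)$, and
  \[ g^*(\sigma\,ds)-(\sigma_1+DG^T\sigma_2)\,dy\prec b^{1/2}. \]
  Since $g^*\varpi\prec b$, Poincar\'e's lemma gives $S_1$ with
  $g^*(\sigma\,ds)-dS_1\prec b$.  Thus $\partial_zS_1\prec b^{1/2}$, and
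  by interpolation
  \[ \sigma_1+DG^T\sigma_2-\nabla_yS_1(y,0)\prec b^{1/4}. \]
  Replace $G$ and $S_1(\cdot,0)$ by Taylor polynomials, and rescale $y$
  by $\varrho=a^C$.  Since $|\sigma|\le3$ and $t\le b$, the set $X$ lies
  in a $\delta$-cell, with $\delta$ dyadic in $[b^{1/6},2b^{1/6})$.  So
  does $X'$.  As $a^{-C}\le\delta^{-\kappa}$, these blocks need no
  further splitting.

  \emph{Step 3: coordinates on the space of leaves.}  In the remaining
  cases take orthonormal parameter coordinates $(y,z)$, where
  $y\in\R^{2r}$ corresponds to the large singular values of $g^*\varpi$
  at the center.  Add to $\partial_{z_i}$ a combination of the
  $\partial_y$ so that the resulting field $Z_i$ is
  $g^*\varpi$-orthogonal to all $\partial_y$.  By the gap, the
  contraction of $Z_i$ with $g^*\varpi$ is $\prec b$.  Let $\Psi(y,z)$
  be the image of $(y,0)$ under the time one flow of $\sum z_iZ_i$.
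  Then $D\Psi(0)$ is the identity.  Since $g^*\varpi$ is closed, the
  homotopy formula for $\Psi(y,\tau z)$, $0\le\tau\le1$, gives
  \[ (g\Psi)^*\varpi=\varpi_0+d\vartheta,\qquad\vartheta\prec b. \]
  Here $\varpi_0$ is the restriction of $g^*\varpi$ to $z=0$.  It is a
  form in $y$ alone, with singular values $\gtrsim a$.  Replace $\Psi$
  by a Taylor polynomial and $g$ by $g\Psi$.  Then $g$ is tame, has
  bounded Lipschitz norm, and
  \begin{equation}
    \label{leaves}
    g^*\varpi=\varpi_0+O(b^{1/3}).
  \end{equation}
  Do the same for $g'$, and put $t_2=(b^{1/3}/a)^{1/4d}$.

  Consider the set of $(y,y')$ such that $(g(y,z),g'(y',z'))$ is within
  $O(t)$ of $\cG$ for some $z,z'$.  By definable choice,
  \eqref{leaves} and Lemma~\ref{iso}(i), it is $b^{1/3}$-isotropic for
  $\varpi_0-\varpi_0'$.  By Lemma~\ref{iso}(ii) it lies within $O(t_2)$
  of a tame set $G_0$ of dimension at most $r+r'$.  The fibers of $\pi$
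  are isotropic too.  So, for each $s$, the set of $y$ with
  $\pi g(y,z)=s+O(t)$ for some $z$ lies within $O(t_2)$ of a tame set
  $F_s$ of dimension at most $r$.

  \emph{Step 4: the case $r\ne r'$.}  Suppose $r'<r$; the other case is
  symmetric.  The projection of $G_0$ to $\R^{2r}$ has dimension less
  than $2r$.  After we drop the points of $X$ that are related by $\cG$
  to no point of $X'$, these $O(a^{-C})$ blocks are harmless at scale
  $t_2$.

  \emph{Step 5: the case $r=r'>0$.}  Put $t_1=a^{\sqrt Q}$.  Over the
  complement of a tame hypersurface, $G_0$ is locally a union of $O(1)$
  graphs of $C^1$ maps $y\mapsto y'$.  By Lemma~\ref{tame}(i) and (ii),
  their derivatives are at most $t_1^{-2r}$ outside the
  $O(t_1)$-neighborhood of a tame hypersurface.  The same holds with
  $y$ and $y'$ exchanged.  The points within $O(t_1)$ of these
  hypersurfaces give blocks that are harmless at scale $t_1$, since
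  $a^{-C}\le t_1^{-\iota}$.

  Sort the other points by cubes of side $t_2$ in $y$ and in $y'$.
  Call two cubes adjacent if they contain points related by $\cG$.
  Each cube has $O(t_1^{-C})$ neighbors.  Color the cubes on each side
  with $O(t_1^{-C})$ colors, so that cubes with a common neighbor have
  different colors.  Between two color classes, adjacency is then a
  matching.

  Apply Lemma~\ref{partition} to the centers of the $O(t_2^{-2r})$
  matched $y$-cubes, each weighted by the $\mathsf w$-weight of its
  partner, with distance $O(t_2)$ and the sets $F_s$.  A group of cubes
  and the group of their partners define a block.  These blocks form a
  layer with crossing number $O(t_2^{-\iota})$.  The first factor of
  each block lies within $O(t_2)$ of the image under $g$ of a tame
  hypersurface.  In all there are
  $O(a^{-C}t_1^{-C})\le t_2^{-\iota}$ such layers, so they are harmless
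  at scale $t_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The cutoffs $\chi_X$ are not uniformly bounded on $L^\infty$, so we
carry them along in the induction.  For a chart of frequency $\Lambda$
put $L=\eta^{-2}(\Lambda_0/\Lambda)^\kappa\le\eta^{-3}$.  An operator
$A:L^2(B_4)\to L^2(B_5)$ is \emph{local} if $\|A\|\lesssim1$ and $A$ is
an average of operators
\[
  g\mapsto a(s)\,g\big(s+h(s)/\Lambda\big),\qquad
  |\partial^\alpha a|\lesssim v^{-l}L^{|\alpha|},\quad
  |\partial^\alpha h|\lesssim L\quad\text{on }B_5,
\]
where $l=O(1)$ does not depend on $\alpha$.

Truncating the kernel of $\chi_X$ to $|s-s'|\le\eta^{-2}/\Lambda$
changes it negligibly and gives a local operator $\tilde\chi_X$.  If
$A$ is local, then so is $A\tilde\chi_X$.  Moreover, if $V$ belongs to a
$\delta$-cell containing $X$, then
\begin{equation}
  \label{local}
  V^*A\tilde\chi_XV\quad\text{is local in the new chart.}
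\end{equation}
To see this, let $\Theta(u')=\Theta(u)+h(\Theta(u))/\Lambda$.  Together
with all their derivatives, $u_1'-u_1=O(L/\varrho\Lambda)$ and
$u_2'-u_2=O(L/\varrho\delta\Lambda)$.  The amplitude acquires the phase
$\Lambda(\tilde S(u_1')-\tilde S(u_1))$, whose derivatives are
$O(L/\varrho)$.  Finally, $L/\varrho\lesssim L(4\delta)^{-\kappa}$,
which is the new value of $L$.

Put $M=v^{\theta/2-1}$ and $\eps_0=(Mv)^c$, with $c$ from
Proposition~\ref{test}.

\begin{prop}
  \label{induction}
  For two charts of frequency $\Lambda$ and any $f\in L^2$, we can write
  $\Pi U^*RU'\Pi f=g+b$, with $g$ supported in $B_4$, so that for every
  local $A$
  \[
    \|b\|_2\lesssim\eta^{-20d}\Lambda^{3\kappa}\eps_0\|f\|_2,\qquad
    \|Ag\|_\infty\lesssim\eta^{-20d}\Lambda^{3\kappa}(J/M)^{1/2}\|f\|_2.
  \]
  Here $J$ is the Jacobian of the chart $U$.
\end{prop}

\begin{proof}
  Suppose first that $\Lambda\le\eta^{-20}$.  If $J\le M$, take $g=0$.
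  Any function $\Pi h$ is a superposition of the functions
  $\one_{B_4}e^{i\zeta\cdot s}$, with coefficients of $L^1$ norm
  $O(\Lambda^{d/2}\|h\|_2)$.  So
  $\|\Pi U^*R\|=\|RU\Pi\|\lesssim\Lambda^{d/2}\eps_0$ by
  Proposition~\ref{test}.  If $J>M$, take $b=0$.  Then
  $\|Ag\|_2\lesssim\|f\|_2$ and
  $\|\partial^\alpha Ag\|_\infty\lesssim
  v^{-l}\Lambda^{d+|\alpha|}\|f\|_2$.  Sobolev's inequality of high
  order on balls of radius $\Lambda^{-2}$ gives
  $\|Ag\|_\infty\lesssim\Lambda^d\|f\|_2$.

  Now let $\Lambda>\eta^{-20}$, and assume the result for frequencies
  at most $4\eta^{c_0}\Lambda$.  This induction has a bounded number of
  steps, because $c_0$ does not depend on complexity.  So all charts
  remain tame and all constants remain bounded.  Apply
  Lemma~\ref{split} with $\mathsf w(p)=\|T_pf\|^2$.  Let $V_i,V_i'$
  belong to the cells containing $X_i,X_i'$, and put
  $f_i=V_i'^*\chi_{X_i'}f$.  By \eqref{bessel},
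  $\|f_i\|^2\le\mathsf w(X_i')$.  By Lemma~\ref{front} and
  \eqref{newchart}, up to a negligible error,
  \begin{align*}
    \Pi U^*RU'\Pi f
    &=\sum_i\chi_{X_i}V_i\,\Pi_1(UV_i)^*R(U'V_i')\Pi_1f_i\\
    &=\sum_i\chi_{X_i}V_i(g_i+b_i),
  \end{align*}
  where $g_i,b_i$ come from the induction hypothesis.  Put
  $g=\sum\tilde\chi_{X_i}V_ig_i$, and let $b$ be the remainder.

  Consider a layer of scale $\delta$, and write
  $K=\eta^{-20d}(\delta\Lambda)^{3\kappa}$.  By \eqref{bessel}, the
  layer contributes $O(K\eps_0\|f\|_2)$ to $\|b\|_2$.  The new Jacobians
  are $J|\det D\Theta_i|$, so \eqref{local} gives
  \[
    |A\tilde\chi_{X_i}V_ig_i(s)|\lesssim
    K(J/M)^{1/2}\,\mathsf w(X_i')^{1/2}.
  \]
  The left side vanishes unless $|s_p-s|\le2d\eta$ for some $p\in X_i$.
  So the layer contributes $O(\delta^{-\kappa}K(J/M)^{1/2}\|f\|_2)$ to
  $\|Ag\|_\infty$.  Summing over the layers finishes the proof, since
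  $\sum_\delta\delta^{-2\kappa}(\delta\Lambda)^{3\kappa}
  \lesssim\Lambda^{3\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  Put $\ell=v\Lambda_0$.  Let $h\in L^2$ be supported in $x_0+B_\ell$,
  and use the chart $x(s)=x_0+\ell s$, $S=0$, $\Lambda=\Lambda_0$.  The
  kernel of $R$ is negligible and rapidly decreasing beyond distance
  $v^{1/2}\ell$.  In the chart, $R$ involves only frequencies
  $O(\ell)=o(\Lambda_0)$.  So $Rh$ differs negligibly from
  $U\Pi U^*RU\Pi U^*h$.  Proposition~\ref{induction}, with $A$ the
  identity, gives
  \[
    \|\one_ERh\|_2\lesssim\Lambda_0^{(20d+3)\kappa}
    \big(\eps_0+(|E|/M)^{1/2}\big)\|h\|_2 .
  \]
  By the decay of the kernel, the same bound holds for all $h\in L^2$.
  Since $\eps_0=v^{c\theta/2}$ and $|E|/M\le v^{\theta/2}$, taking
  $\kappa$ small proves \eqref{goal} and part (a).

  For (b), let $\|f\|_2=1$, so that $|f|\le1$, and fix a large integer
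  $l$.  For $\theta=1/l,\dots,(l-1)/l$, the set where
  $v^{1-\theta}<|f|^2\le v^{1-\theta-1/l}$ has measure at most
  $v^{\theta-1}$.  By (a), the integral of $|f|^q$ over it is
  \[
    \lesssim v^{2\gamma\theta+(q-2)(1-\theta-1/l)/2}
    \le v^{(q-2)(1-1/l)/2}.
  \]
  The same bound is trivial on the set where $|f|^2\le v^{1-1/l}$.
\end{proof}

\subsection{Proof of Theorem \ref{lifshitz}}

From now on constants may depend on the model, and $\theta>0$ is small
and fixed.  We refer to \cite{Kuc} for Floquet theory.  The cube
$[-\pi,\pi]^d$ is covered by finitely many patches, on each of which
$\lambda$ is the lowest eigenvalue of a real analytic Hermitian matrix
$\mathsf M(\xi)\ge0$.  This matrix represents the Floquet operator in an
analytic orthonormal basis of a spectral subspace.  Thus $\lambda$ is
Lipschitz, the functions $\lambda$ and $v(\cdot)$ are subanalytic, and
$v(\eps)\asymp\eps^\alpha$ with $\alpha$ rational \cite{DM}.

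By Thomas' theorem \cite{Tho}, the set $\{\lambda=0\}$ has measure zero.
By the \L{}ojasiewicz inequality, $|\Omega_\eps|$ is then bounded by a
positive power of $\eps$, and so $\alpha>0$.  Testing $\mathsf M$ on a
null vector at a zero $\xi_0$ gives
$\lambda(\xi)\lesssim|\xi-\xi_0|^2$, whence $\alpha\le d/2$.

Let $\mathcal H_+$ be the non-negative spectral subspace of $H_0$, and
let $\mathcal H_-$ be the negative spectral subspace of $H_0+\bar V$.
The form of $H_\omega$ is non-negative on $\mathcal H_+$ and at most
$-a_*$ on $\mathcal H_-$.  In each Floquet fiber the number of negative
eigenvalues of $H_0+t\bar V$ is independent of $t$.  Hence the two
subspaces are complementary, with bounded projections
$\psi\mapsto\psi_\pm$.  For real $e$,
\begin{equation}
  \label{gap}
  \re\langle\psi_+-\psi_-,(H_\omega-e)\psi\rangle\ge
  \langle\psi_+,(H_\omega-e)\psi_+\rangle+(a_*+e)\|\psi_-\|^2.
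\end{equation}
In particular, $H_\omega$ has no spectrum in $(-a_*,0)$.  Put
$Q_\eps=\one_{[0,\eps]}(H_\omega)$ and let $\mathcal T$ be the trace per
unit volume, so that $N(\eps)-N(0^-)=\mathcal T(Q_\eps)$.  It suffices
to show that, for small $\eps$,
\begin{equation}
  \label{twosided}
  \exp\big(-\eps^{-\alpha-(d+1)\theta}\big)\le\mathcal T(Q_\eps)\le
  \exp\big(-\eps^{-\alpha+(d+3)\theta}\big).
\end{equation}

\begin{proof}[Proof of the lower bound]
  Choose an ellipsoid $\xi_0+G(B_1)\subset\Omega_\eps$ inside one patch,
  with $|\det G|\gtrsim\eps^\alpha$.  Choose a unit eigenvector $e(\xi)$
  of $\mathsf M(\xi)$ for $\lambda(\xi)$ subanalytically, and fix
  $l\ge1/\theta$.  Cell decomposition and Lemma~\ref{tame}(i), (ii) hold
  in subanalytic families as well \cite{DM}.  Applying them to
  successive derivatives, we see that $e(\xi_0+G\,\cdot)$ has $C^l$ norm
  $O(1)$ on a ball of radius $\gtrsim1$.  Integrate the corresponding
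  Bloch functions against a bump adapted to this ball, and normalize.
  This gives a unit vector $\psi$ with $\|H_0\psi\|\le\eps$ and, by
  Parseval's identity,
  \[ \sum_n|G^Tn|^{2l}\,\|\psi\|^2_{L^2(n+[0,1]^d)}\lesssim1. \]
  So $\psi$ has norm $O(\eps)$ outside the union $Y$ of the
  $O(\eps^{-\alpha-d\theta})$ cells with $|G^Tn|\le\eps^{-\theta}$.

  By \eqref{law}, with probability at least
  $\exp(-\eps^{-\alpha-d\theta-o(1)})$ we have $\omega_n\le\eps$ for all
  $n$ whose potential meets $Y$.  Then $\|H_\omega\psi\|\lesssim\eps$,
  so $\operatorname{tr}(\one_YQ_{K\eps}\one_Y)\ge1/2$ for a constant
  $K$.  The expectation of this trace is $|Y|\,\mathcal T(Q_{K\eps})$.
\end{proof}

\begin{proof}[Proof of the upper bound]
  As in \cite{Klo,KW}, we compare $H_\omega$ with a lattice operator.
  Let $K$ be a large constant, and let $\mathsf P$ be the projection in
  $\ell^2(\Z^d)$ onto the frequencies in $\Omega_{2K\eps}$.  Put
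  $M=\eps^{(d+2)\theta-\alpha}$.

  \emph{Step 1: if $E\subset\Z^d$ has at most $M$ points, then
    $\|\one_E\mathsf P\|=o(1)$.}  Extend a sequence in the range of
  $\mathsf P$ to a function $f$ on $\R^d$ with frequencies in
  $\Omega_{2K\eps}$.  Write $f=\sum f_j$ according to frequency cubes of
  side $r=\eps^\theta$.  On each cube, $\mathsf M$ is within $O(\eps)$ of
  a Taylor polynomial of degree $O(1/\theta)$.  So $\hat f_j$ is
  supported in a semialgebraic set of bounded complexity whose
  ellipsoids have volume $O(\eps^\alpha)$.

  Tile $\R^d$ by cubes of side $1/r$.  For each tile that meets $E$,
  take a rescaled translate $w_i$ of a fixed Schwartz function, with
  $|w_i|\ge1$ on the tile and frequencies $O(r)$.  Put
  $W=\sum|w_i|^2$.  By band limitation and orthogonality,
  \[
    \sum_{n\in E}|f(n)|^2\lesssim\sum_i\|fw_i\|_2^2
    \lesssim\sum_j\int|f_j|^2W.
  \]
  We have $W\lesssim1$ and
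  $|\{W>r\}|\lesssim r^{-d-1}M=\eps^{\theta-\alpha}$.  By
  Theorem~\ref{main}(a), the last sum is $o(\|f\|_2^2)$.

  \emph{Step 2: bad boxes are rare.}  Let $h$ be $2-\lambda/K\eps$
  truncated to $[0,1]$, and put $\mathsf H=1-h(D)+\omega$ on
  $\ell^2(\Z^d)$.  Let $c_1=(\mu/100)^2$.  Call a box
  $\mathsf B\subset\Z^d$ of side $\ell=\lceil\eps^{-2}\rceil$ \emph{bad}
  if it supports a unit vector $F$ with
  $\langle F,\mathsf HF\rangle\le c_1$.  Such an $F$ satisfies
  $\|F-\mathsf PF\|^2\le c_1$ and $\sum\omega_n|F(n)|^2\le c_1$.

  The operator $\mathsf P(\omega-\mu)\one_{\mathsf B}\mathsf P$ is a sum
  of $\ell^d$ independent centered rank one terms.  Their norms, and the
  norm of the sum of their variances, are at most $|\Omega_{2K\eps}|$,
  which is bounded by a positive power of $\eps$.  By the matrix
  Bernstein inequality \cite{Tro}, the operator has norm $o(1)$ on an
  event $\mathcal A$ of probability at least $1/2$.

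  Suppose that $\mathsf B$ is bad for $\omega$, with vector $F$.  For
  every $\omega'\in\mathcal A$ we have
  $\sum\omega_n'|F(n)|^2\ge\mu-2\sqrt{c_1}-o(1)$.  So the sites where
  $\omega_n\ne\omega_n'$ carry at least $\mu/2$ of $|F|^2$.  By Step 1,
  the sites where $|F(n)|^2>1/M$ carry at most $\mu/4$.  Put
  $a_n=|F(n)|^2$ at the other sites and $a_n=0$ at these.  Then
  \[
    \|a\|_2\le M^{-1/2},\qquad
    \sum_{n:\,\omega_n\ne\omega_n'}a_n\ge\mu/4
    \quad\text{for all }\omega'\in\mathcal A.
  \]
  This says that the convex distance from $\omega$ to $\mathcal A$ is at
  least $t=\mu M^{1/2}/4$.  By Talagrand's inequality \cite{Tal}, the
  probability of this is at most $2e^{-t^2/4}=2\exp(-\mu^2M/64)$.

  \emph{Step 3: states near the edge live on bad boxes.}  Let $(e_j)$
  be an orthonormal basis of $L^2(\operatorname{supp}V_1)$, and
  associate with $\psi$ the $\mathbb C^l$-valued sequence
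  \[
    F(n)=\big(\langle\psi,(V_1^{1/2}e_j)(\cdot-n)\rangle\big)_{j\le l}.
  \]
  This map is bounded and commutes with lattice translations.  For
  large $l$ it is bounded below on the spectral subspace of $H_0$ for
  $[0,1/l]$.  Otherwise, compactness in the Floquet fibers would give a
  non-zero Bloch solution of $H_0\phi=0$ with $V_1\phi=0$, contrary to
  unique continuation.

  Let $\psi$ be a unit vector in the range of $Q_\eps$.  By \eqref{gap}
  with $e=0$,
  \[
    \langle\psi_+,H_0\psi_+\rangle+\langle\psi_+,V_\omega\psi_+\rangle
    +\|\psi_-\|^2\lesssim\eps.
  \]
  So $\psi$ is within $O(K^{-1/2}+\eps^{1/2})$ of the spectral subspace
  of $H_0$ for $[0,K\eps]$, and
  $\sum\omega_n|F(n)|^2\le\langle\psi,V_\omega\psi\rangle\lesssim\eps$.
  The implied constants do not depend on $K$.  For large $K$ and small
  $\eps$ it follows that $\|F\|\asymp1$ and
  $\langle F,\mathsf HF\rangle\le c_1\|F\|^2/4$.

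  Summing $\ell^{-d}\one_{\mathsf B}\mathsf H\one_{\mathsf B}$ over all
  translates of the box replaces $h$ by its Fej\'er mean.  Since $h$ has
  Lipschitz constant $O(1/\eps)$, this changes $\mathsf H$ by $o(1)$ in
  norm.  Hence
  \[
    c_1\sum_{\mathsf B\text{ not bad}}\ell^{-d}\|\one_{\mathsf B}F\|^2
    \le\tfrac12c_1\|F\|^2,
  \]
  and at least half of $\|F\|^2$ lies on the union of the bad boxes.
  Let $Y_\omega$ be the union of the supports of $V_1(\cdot-n)$ over the
  sites $n$ of bad boxes.  We have shown that
  $Q_\eps\lesssim Q_\eps\one_{Y_\omega}Q_\eps$.  The trace of $Q_\eps$
  over a unit cell is bounded uniformly in $\omega$.  So, by the
  cyclicity of $\mathcal T$,
  \[
    \mathcal T(Q_\eps)\lesssim
    \mathcal T(\one_{Y_\omega}Q_\eps\one_{Y_\omega})
    \lesssim\ell^d\exp(-\mu^2M/64).
  \]
  This completes the proof of \eqref{twosided} and of
  Theorem~\ref{lifshitz}.
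\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}

Theorem~\ref{main} determines the smallest volume in which a function
with semialgebraic spectrum can be concentrated, and
Theorem~\ref{lifshitz} extends the theorem of Klopp and Wolff to all
dimensions and to multiple edges.  Both results are sharp only at the
level of exponents.  We have not tried to replace the loss
$v^{-\kappa}$ by a power of a logarithm.

We do not settle the $L^2$ restriction problem for all $q$.  The number
$\gamma$ produced by the proof is small and depends on $k$.  Some limit
on $q$ in Theorem~\ref{main}(b) is necessary, because for large $q$ one
must also test on ellipsoids that $\Omega$ fills only in part.  The
natural candidate for the norm is then the supremum of
$|\mathcal E\cap\Omega|^{1/2}|\mathcal E|^{-1/q}$ over all ellipsoids
$\mathcal E$.  The induction in Proposition~\ref{induction} loses only
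an arbitrarily small power and does not involve $q$.  The obstacle lies
in Proposition~\ref{test}: our computation discards the caustics of the
partial Fourier transforms, and a sharp bound for larger $q$ would have
to account for them.

\end{document}
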